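\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ux}{\underline{x}}
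\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Herm}{Herm}

\title{Cumulants of all orders for random spherical harmonics:\\ Berry's logarithm in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a Gaussian spherical harmonic of unit wave number on the $d$-dimensional sphere of radius $R$. We find the asymptotics as $R\to\infty$ of every cumulant of its nodal volume, of its number of critical points, and of the volume of the common zeros of several independent copies. The $p$-th cumulant converges after division by $R^d$ if $p<d$, by $R^d\log R$ if $p=d$, and by $R^p$ if $p>d$. In the last two regimes the limits are explicit traces, built from the geodesic flow and from the Hessian of the Kac--Rice density with respect to the spectral measure. For the nodal volume these traces never vanish. Berry's logarithmic variance is the case $p=d=2$. The proof rests on an exact identity that extends Berry's cancellation to cumulants of any order, and it applies to a general class of scale-invariant local statistics. We deduce the convergence of all standardized moments, and concentration at the optimal polynomial scale for all the elements of a random eigenbasis.
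\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Nodal volume and critical points of a random spherical harmonic}

We first state our results for two classical random variables. Fix $d\geq2$ and write $s_j$ for the volume of the unit sphere $\S^j$. Given a degree $\ell\geq1$, set
\[
\lambda=\frac{d-1}{2},\qquad R=\ell+\lambda,\qquad S_R=R\,\S^d .
\]
Let $f=f_\ell$ be the centered, rotation-invariant Gaussian spherical harmonic of degree $\ell$ on $S_R$, with unit variance at each point. As $\ell\to\infty$ it converges locally to Berry's field $f_\infty$, the stationary Gaussian field on $\R^d$ whose spectral measure is the uniform probability $\sigma$ on $\S^{d-1}$. We denote by $\cV_\ell$ the $(d-1)$-volume of $f^{-1}(0)\subset S_R$, and by $\cN_\ell$ the number of critical points of $f$. The nodal volume on the unit sphere is $R^{1-d}\cV_\ell$.

Ancona, Gass, Letendre and Stecconi~\cite{AGLS} proved that, for non-degenerate stationary fields whose correlations decay fast enough, each cumulant $\kappa_p$ of such a quantity converges after division by the volume $R^d$. Monochromatic waves fall outside their theory for two reasons. The Helmholtz equation makes the jets degenerate, and the covariance decays like $r^{-\lambda}$, which is not square integrable.

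For these waves the variance has been studied extensively. Berry~\cite{Ber} predicted that a cancellation takes place in dimension $2$ and leaves a variance of order $R^2\log R$. Wigman~\cite{Wig} proved that $\Var\cV_\ell\sim\frac1{32}R^2\log R$ when $d=2$, and Cammarota--Wigman~\cite{CW} that $\Var\cN_\ell\sim\frac{1}{27\pi^2}R^2\log R$. Central Limit Theorems (CLT) followed in~\cite{MRW,CM}, moderate deviations in~\cite{MaRT}, and planar analogues in~\cite{NPR}. For $d\geq3$ the variance carries no logarithm: Marinucci--Rossi--Todino~\cite{MRT} showed that $\Var\cV_\ell=O(R^d)$ and asked whether a CLT holds, and Gass~\cite{Gas25} obtained the exact order and the CLT for Berry's field. These works compare the statistic in $L^2$ with finitely many of its Wiener chaoses, or compute a two-point function. Neither method gives access to $\kappa_p$ for $p\geq3$.

We show that the logarithm is present in every dimension. It occurs in the cumulant of order $d$, and the volume law of~\cite{AGLS} fails from that order on. Set
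\[
L_p(R)=\begin{cases}R^d&\text{if }2\leq p<d,\\ R^d\log R&\text{if }p=d,\\ R^p&\text{if }p>d.\end{cases}
\]

\begin{thm}[Cumulants of the nodal volume]\label{thm:vol}
For all $d\geq 2$ and $p\geq2$, the ratio $\kappa_p(\cV_\ell)/L_p(R)$ has a finite limit $v_{p,d}$ as $\ell\to\infty$. If $p\geq d$ or $p=2$, then $(-1)^pv_{p,d}>0$.
\end{thm}

\begin{thm}[Cumulants of the number of critical points]\label{thm:crit}
For all $d\geq 2$ and $p\geq2$, the ratio $\kappa_p(\cN_\ell)/L_p(R)$ has a finite limit $n_{p,d}$ as $\ell\to\infty$. It is positive if $p=2$, and if $p\geq d$ is even. When $d=2$ we have $(-1)^pn_{p,2}>0$ for all $p\geq2$.
\end{thm}

\begin{rem}\label{rem:explicit}
The limits are explicit for $p\geq d$. We recover $v_{2,2}=\frac1{32}$ and $n_{2,2}=\frac1{27\pi^2}$, and we find $v_{3,3}=-\frac{31\pi^3}{375\sqrt3}$. With $c_j=4^{-j}\binom{2j}{j}$ and $c_{-1}=0$, we have for all $p\geq3$:
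\begin{align*}
v_{p,2}&=\frac{(p-1)!}{2}\Big(\frac{-\pi}{4\sqrt2}\Big)^p\sum_{j\geq1}(4j+1)\,(c_{j-1}c_{j+1})^p,\\
n_{p,2}&=\frac{(p-1)!}{2}\Big(\frac{-1}{3\sqrt3}\Big)^p\sum_{j\geq1}(4j+1)\,(2c_{j-1}c_{j+1}-c_{j-2}c_{j+2})^p .
\end{align*}
Thus, for the nodal length on the unit sphere $\S^2$, each cumulant of order at least $3$ converges to a non-zero constant without any normalization.
\end{rem}

\subsection{Cumulants asymptotics for homogeneous local statistics}\label{ss:general}

From now on $f$ and $f_\infty$ take values in $\R^k$, for a fixed $k\geq1$, and have independent components distributed as above. For $x\in S_R$ we identify $T_xS_R$ isometrically with $\R^d$ and write $f^x=f\circ\exp_x$. Let $\B$ be the closed unit ball of $\R^d$. A \emph{homogeneous local statistic} is a sequence
\[
X_\ell=\int_{S_R}F_\ell(f^x)\dx x ,
\]
where the Borel maps $F_\ell:\cC^2(\B,\R^k)\to\R$, given for $\ell$ large and for $\ell=\infty$, satisfy the following.

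\begin{description}
\item[Invariance (Inv).] For all $\ell\leq\infty$, $t>0$, $Q\in O(k)$ and $O\in O(d)$, we have $F_\ell(t\,Q\circ h\circ O)=F_\ell(h)$.
\item[Moments (Mom).] For all $q\geq1$, we have $\sup_\ell\E|F_\ell(f^x)|^q<\infty$.
\item[Stability (Stab).] There are $c,C>0$ such that, for all finite $\ell$ and $\epsilon\in(0,1)$, with probability at least $1-C\epsilon^c$ we have $|F_\ell(h)-F_\ell(f^x)|\leq C\epsilon^c$ whenever $\|h-f^x\|_{\cC^2(\B)}\leq\epsilon$.
\item[Limit (Lim).] Almost surely, $F_\ell(h_\ell)\to F_\infty(f_\infty)$ whenever $h_\ell\to f_\infty$ in $\cC^2(\B)$.
\end{description}

The limits are described by one kernel. For $h$ in the Cameron--Martin space of $f_\infty$, let
\[
\Lambda(h^{\otimes4})=\frac{\mathrm d^4}{\mathrm dt^4}\Big|_{t=0}\E F_\infty(f_\infty+th).
\]
In Section~\ref{ss:approx} we extend this symmetric $4$-linear form to the plane waves $e_{u,z}(y)=e^{\ii u\cdot y}z$, where $u\in\S^{d-1}$ and $z\in\C^k$. Define $E_u[M]$, linearly in the $k\times k$ matrix $M$, by $E_u[z{z'}^*]=e_{u,z}\otimes\overline{e_{u,z'}}$. Let $\Herm_k$ be the real space of Hermitian matrices, with inner product $\Tr(MN)$. The \emph{response kernel} of $(X_\ell)$ is the endomorphism $a(u,v)$ of $\Herm_k$ given by
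\[
\langle M,a(u,v)N\rangle=\Lambda\big(E_u[M]\otimes E_v[N]\big),\qquad u,v\in\S^{d-1}.
\]
It is smooth and depends only on $u\cdot v$. If $k=1$ it is a real number. It defines three self-adjoint operators on $\Herm_k$-valued functions.
\begin{itemize}
\item $A$ is the integral operator with kernel $a$ on $L^2(\S^{d-1},\sigma)$.
\item $A_0$ is the integral operator with kernel $a$ on an equator $\S^{d-2}\subset\S^{d-1}$, equipped with its uniform probability measure.
\item $\cA=\Pi A\Pi$ acts on $L^2$ of the unit tangent bundle of $\S^d$. Here $A$ acts in each fiber, and $\Pi$ is the average along the geodesic flow, that is, the normalized X-ray transform.
\end{itemize}

\begin{thm}[Cumulants asymptotics]\label{thm:main}
Let $(X_\ell)$ be a homogeneous local statistic and $p\geq2$. As $\ell\to\infty$, the following hold.
\begin{enumerate}
\item If $p<d$, then $R^{-d}\kappa_p(X_\ell)$ converges to the absolutely convergent integral $\gamma_p$ of~\eqref{eq:gamma}.
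\item If $p=d$, then, with $\epsilon_2=\frac14$ and $\epsilon_d=\frac12$ for $d\geq3$,
\[
\frac{\kappa_d(X_\ell)}{R^d\log R}\longrightarrow\epsilon_d\Big(\frac{(2\pi)^ds_{d-2}}{s_{d-1}^2}\Big)^d\Tr(A_0^d).
\]
\item If $p>d$, then $\cA^p$ is trace class and
\[
\frac{\kappa_p(X_\ell)}{R^p}\longrightarrow\frac{(p-1)!}{2}\Big(\frac{(2\pi)^d}{2s_{d-1}}\Big)^p\Tr(\cA^p).
\]
\end{enumerate}
If $A_0\neq0$, then the limit is positive for $p=2$ and for every even $p\geq d$.
\end{thm}

The next result shows that the theorem covers zero sets of any codimension, as well as critical points.

\begin{thm}[Zero sets and critical points]\label{thm:examples}
The $(d-k)$-volume of $f^{-1}(0)$, for $1\leq k\leq d$, and the number of critical points of $f$, for $k=1$, are homogeneous local statistics with $A_0\neq0$. The response kernel of $\cV_\ell$ is
\begin{equation}\label{eq:avol}
a(u,v)=-\frac{2\sqrt d\,s_{d-1}}{(d+2)s_d}\Big((u\cdot v)^2-\frac1d\Big).
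\end{equation}
When $d=2$, that of $\cN_\ell$ is $\frac{1}{3\sqrt3\,\pi}(\cos4\theta-2\cos2\theta)$, where $\cos\theta=u\cdot v$.
\end{thm}

\subsection{Limit theorems and other corollaries}

The first consequence is a CLT in which all moments converge.

\begin{cor}[Convergence of moments]\label{cor:clt}
If $A_0\neq0$, then $(X_\ell-\E X_\ell)/\sqrt{\Var X_\ell}$ converges to a standard Gaussian variable, in distribution and in the sense of moments.
\end{cor}

High moments also give a probability bound strong enough to control a whole eigenbasis.

\begin{cor}[Concentration and random eigenbases]\label{cor:conc}
For every homogeneous local statistic and all $\epsilon,m>0$, we have
\[
\P\big(|X_\ell-\E X_\ell|>R^{\frac d2+\epsilon}\big)=O(R^{-m}).
\]
In particular, choose a Haar-distributed orthonormal basis in each eigenspace of the unit sphere. Almost surely, for $\ell$ large, every basis element of degree $\ell$ has nodal volume within $\ell^{1-d/2+\epsilon}$ of $R^{1-d}\E\cV_\ell$, and has a number of critical points within $\ell^{d/2+\epsilon}$ of $\E\cN_\ell$.
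\end{cor}

By Corollary~\ref{cor:clt}, the exponent $d/2$ cannot be lowered.

\subsection{Discussion of the hypotheses and of the results}

Homogeneous local statistics form a vector space, and $a$ depends linearly on the statistic. Joint cumulants, for instance those of $(\cV_\ell,\cN_\ell)$, therefore follow by polarization.

The limits for $p>d$ are formally the cumulants of a quadratic form in a white noise on the space of great circles. A white noise on the space of lines appears in the work of Gass--Peccati--Stecconi~\cite{GPS}, where it drives linearly the observables of Berry's field that are dominated by their second chaos. For homogeneous statistics this linear response is zero, and Theorem~\ref{thm:main} identifies the quadratic one.

The theorem cannot be proved one chaos at a time. Let $d\geq4$ and let $Y$ be the fourth chaos component of $\cV_\ell$, whose variance has order $R^d$ (Section~\ref{ss:positive}). The contraction formula for fourth cumulants~\cite[Section~5.2]{NP} gives $\kappa_4(Y)\geq c\Var(Y)^2/R^{d-1}$, because the eigenspace has dimension of order $R^{d-1}$. So $\kappa_4(Y)\geq cR^{d+1}$, which is much larger than $\kappa_4(\cV_\ell)$. The excess is cancelled by the other chaoses.

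Three limitations should be noted. The cancellation uses the full rotation group, so we do not treat test functions or Euclidean domains. The number of nodal domains is not local and is not covered. Finally, we do not prove that $\gamma_p\neq0$ for $3\leq p<d$.

\subsection{Strategy of proof}

Formally, $\kappa_p(X_\ell)$ is a sum over connected graphs on $p$ points of $S_R$, in which an edge of length $r$ has size $r^{-\lambda}$. In~\cite{Gas23,AGLS} the Kac--Rice density of a cumulant is bounded by a sum over $2$-edge-connected graphs. We borrow the idea of sorting diagrams by edge connectivity, but connectivity $2$ is too weak here.

Our starting point is that every power of $X_\ell$ is invariant under rotations and dilations of $f$, and so has no second chaos. (Cancellations of low-order chaoses for norm-constrained waves are studied in~\cite{GMPPS}.) We deduce that the graphs which can be disconnected by removing at most three edges contribute exactly zero. This resembles the skeleton expansions of many-body theory~\cite{LW}, with a vanishing self-energy. We do not know that the diagram series converges, so we define the remaining sum by a finite formula.

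The remaining sum is estimated by continuing a Gaussian integral analytically in its covariance matrix. No multi-point Kac--Rice density appears, so degenerate jets cause no difficulty. Up to a factor $s^\epsilon$, configurations of diameter about $s$ contribute at most $R^ds^{p-d}$. Summing over dyadic $s\leq R$ explains the three regimes. For $p\geq d$, the leading terms come from $4$-regular graphs, and they all oscillate except for the cycles with doubled edges. These cycles give the traces.

\subsection{Organization of the paper}

Section~\ref{s:graphs} contains the cancellation identity and the decoupling inequality, in an abstract Gaussian space. Section~\ref{s:local} studies the expansion of $f$ around a point. Section~\ref{s:bounds} combines the two. Theorem~\ref{thm:main} is proved in Section~\ref{s:main}, Theorem~\ref{thm:examples} in Section~\ref{s:examples}, and the other statements in Section~\ref{s:cor}. Throughout, $c$ and $C$ are positive constants that may depend on $d$, $k$, $p$ and the statistic, but not on $\ell$.

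\section{Cumulants and edge-connected graphs}\label{s:graphs}

We introduce a multilinear form that keeps only the $4$-edge-connected diagrams of a cumulant. We show that it equals the cumulant for our statistics, and that it is small on weakly correlated variables. In this section, $H$ is a separable Hilbert space of centered jointly Gaussian variables, and all random variables are measurable with respect to $H$.

\subsection{Reduced cumulants}

For $F\in L^2$, let $\Lambda_n(F)\in H^{\otimes n}$ be the symmetric tensor such that $\langle\Lambda_n(F),\xi^{\otimes n}\rangle=\E[F\,\mathrm{He}_n(\xi)]$ for all unit $\xi\in H$, where $\mathrm{He}_n$ is the monic Hermite polynomial. We have $\|\Lambda_n(F)\|\leq\sqrt{n!}\,\|F\|_2$.

A \emph{graph} $G$ has no loop and has $G_{ij}\geq0$ edges between the vertices $i$ and $j$. A \emph{cut} is a partition of the vertices into two non-empty sets, and its \emph{size} is the number of edges joining them. The graph is \emph{$4$-edge-connected} if all its cuts have size at least $4$. If $\cJ$ is a partition of the vertices, $G/\cJ$ is obtained by contracting each block and deleting the loops.

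Given variables $F_i\in L^2$ indexed by the vertices, contract the tensors $\Lambda_{\deg i}(F_i)$ along the edges of $G$ and divide by $\prod_{i<j}G_{ij}!$. We denote the result by $[G;(F_i)]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|[G;(F_i)]|\leq C_G\prod_i\|F_i\|_2 .
\end{equation}

We use the diagram formula~\cite[Chapter~3]{Jan} in the following form. Take $p$ jointly Gaussian copies of $H$ such that $\E[\xi^{(i)}\eta^{(j)}]=t_{ij}\E[\xi\eta]$, where $t$ is a correlation matrix. If $F_1,\dots,F_p$ are polynomials and $F_i^{(i)}$ is $F_i$ evaluated on the $i$-th copy, then
\begin{equation}\label{eq:diagram}
\E\prod_iF_i^{(i)}=\sum_Gt^G\,[G;(F_i)],\qquad\text{where } t^G=\prod_{i<j}t_{ij}^{G_{ij}} .
\end{equation}
Moreover, the joint cumulant $\kappa(F_1,\dots,F_p)$ is the sum of $[G;(F_i)]$ over connected graphs.

\begin{dfn}[Reduced cumulant]
Let $p\geq2$ and let $F_1,\dots,F_p$ be polynomials. We denote by $\cK(F_1,\dots,F_p)$ the sum of $[G;(F_i)]$ over the $4$-edge-connected graphs on $\{1,\dots,p\}$. We denote by $\cK_4(F_1,\dots,F_p)$ the part of this sum in which all vertices have degree $4$.
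\end{dfn}

\begin{lem}[A finite formula]\label{lem:finite}
The difference $\cK(F_1,\dots,F_p)-\kappa(F_1,\dots,F_p)$ is a finite linear combination, with universal coefficients, of terms $[\Gamma;(F_J)_{J\in\cJ}]$. Here $\cJ$ is a partition of $\{1,\dots,p\}$, $F_J=\prod_{i\in J}F_i$, and $\Gamma$ is a graph on $\cJ$, with at least one edge, in which any two vertices are separated by a cut of size at most $3$. In particular, $\cK$ extends to a continuous multilinear form on $(L^{2p})^p$, with a norm depending only on $p$.
\end{lem}

\begin{proof}
Apply~\eqref{eq:diagram} with one copy of $H$ for each block of $\cJ$, first to the $F_i$ and then to the $F_J$. Comparing the coefficients of $t^\Gamma$ gives
\begin{equation}\label{eq:quotient}
\sum_{G:\ G/\cJ=\Gamma}[G;(F_i)]=[\Gamma;(F_J)] .
\end{equation}
By inclusion--exclusion over the sets $\mathfrak C$ of cuts of $\{1,\dots,p\}$,
\[
\mathbf 1\{G\text{ is $4$-edge-connected}\}=\sum_{\mathfrak C}(-1)^{|\mathfrak C|}\,\mathbf 1\{\text{each cut in $\mathfrak C$ has size at most }3\}.
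\]
Given $\mathfrak C$, let $\cJ$ be the coarsest partition that refines all its elements. The last indicator depends only on $\Gamma=G/\cJ$. Any two blocks of $\cJ$ are separated by a cut of $\mathfrak C$, so only finitely many $\Gamma$ occur, and they have the stated separation property. We now sum over $G$ using~\eqref{eq:quotient}. The graph $\Gamma$ has no edge exactly when each cut in $\mathfrak C$ has size $0$. By the same inclusion--exclusion, these terms add up to the sum over connected $G$, which is $\kappa$. Continuity follows from~\eqref{eq:CS} and H\"older's inequality.
\end{proof}

By~\eqref{eq:CS}, the form $\cK_4$ extends continuously as well.

\subsection{Berry's cancellation to all orders}

\begin{lem}[Existence of a light vertex]\label{lem:light}
Each graph $\Gamma$ occurring in Lemma~\ref{lem:finite} has a vertex whose degree is odd or equal to $2$.
\end{lem}

\begin{proof}
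Assume that all degrees are even, and replace $\Gamma$ by a connected component that contains an edge. For a set $U$ of vertices, let $\partial U$ be the number of edges leaving $U$. If $U$ is proper and non-empty, then $\partial U$ is even and positive. Hence any two vertices are separated by a set $U$ with $\partial U=2$.

Take $U$ minimal with $\partial U=2$, and suppose that it contains two vertices. Separate them by $U'$ with $\partial U'=2$. After replacing $U'$ by its complement if needed, $U\cup U'$ is proper. Since
\[
\partial(U\cap U')+\partial(U\cup U')\leq\partial U+\partial U'=4,
\]
we get $\partial(U\cap U')=2$. This contradicts minimality, so $U$ is a vertex of degree $2$.
\end{proof}

\begin{prop}[Exact cancellation]\label{prop:ward}
If $(X_\ell)$ satisfies \textup{(Inv)} and \textup{(Mom)}, then $\kappa_p(X_\ell)=\cK(X_\ell,\dots,X_\ell)$ for all $p\geq2$.
\end{prop}

\begin{proof}
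The field $f$ is a standard Gaussian vector in a space $H$ of finite dimension, on which $O(d+1)\times O(k)$ acts irreducibly. For $j\geq1$, the variable $X_\ell^j$ is invariant under this group. In particular it is even, so that $\Lambda_n(X_\ell^j)=0$ for odd $n$. The symmetric operator $\Lambda_2(X_\ell^j)$ commutes with the group, so it is scalar. Its trace is $\E[X_\ell^j(\|f\|_H^2-\dim H)]$. This is zero, because $X_\ell$ depends only on $f/\|f\|_H$, which is independent of $\|f\|_H$. Thus $\Lambda_2(X_\ell^j)=0$. By Lemma~\ref{lem:light}, every correction term of Lemma~\ref{lem:finite} vanishes.
\end{proof}

\subsection{A decoupling inequality}

\begin{prop}[Decoupling]\label{prop:dec}
There are $c_0,C>0$, depending only on $p$, with the following property. Let $\cI$ be a partition of $\{1,\dots,p\}$ with at least two blocks. For $I\in\cI$, let $H_I\subset H$ have dimension at most $N$, and let $P_I$ be the orthogonal projection onto $H_I$. Assume that $F_i$ is $H_I$-measurable for $i\in I$, that $\|F_i\|_{2p}\leq1$, and that $\|P_IP_{I'}\|_{\mathrm{HS}}\leq\rho_{II'}$ for $I\neq I'$, where $0<\rho_{II'}\leq c_0$. Then
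\[
|\cK(F_1,\dots,F_p)|\leq CN^C\max_\Gamma\rho^\Gamma ,
\]
where $\Gamma$ ranges over the $4$-edge-connected graphs on $\cI$ with multiplicities at most $4$. If all blocks are singletons, then also $|(\cK-\cK_4)(F_1,\dots,F_p)|\leq CN^C(\max\rho_{II'})^{2p+1}$.
\end{prop}

\begin{proof}
By density, we may assume that $F_i$, for $i\in I$, is a polynomial in an orthonormal basis $\zeta_I$ of $H_I$. The covariance matrix of $(\zeta_I)_{I\in\cI}$ is $\mathrm{Id}+Q$, where the diagonal blocks of $Q$ are zero and $\|Q_{II'}\|_{\mathrm{HS}}\leq\rho_{II'}$.

\paragraph*{Step 1: Deforming the covariance.}
Let $Q(z)$ have blocks $z_{II'}Q_{II'}$, where $z_{II'}=z_{I'I}$ and $|z_{II'}|\leq2c_0/\rho_{II'}$. If $c_0$ is small and $z$ is real, then $\mathrm{Id}+Q(z)$ is a covariance matrix. The reduced cumulant of the same polynomials under this covariance is
\[
\cK(z)=\sum_{G\ 4\text{-edge-connected}}z^{G/\cI}\,[G;(F_i)] .
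\]
This polynomial contains only monomials $z^\Gamma$ with $\Gamma$ $4$-edge-connected.

\paragraph*{Step 2: A bound for complex parameters.}
By Lemma~\ref{lem:finite} and~\eqref{eq:diagram}, $\cK(z)$ is a universal linear combination of Taylor coefficients at $t=\mathrm{Id}$, of bounded order, of the functions
\[
\Psi_\cJ(t,z)=\int\prod_iF_i\big(\zeta_{J(i),I(i)}\big)\,q_E(\zeta)\dx\gamma(\zeta),\qquad \mathrm{Id}+E=t\otimes(\mathrm{Id}+Q(z)).
\]
Here $t$ is a symmetric matrix indexed by $\cJ$ with unit diagonal, $I(i)$ and $J(i)$ are the blocks containing $i$, and $\gamma$ is the standard Gaussian measure. The function
\[
q_E(\zeta)=\det(\mathrm{Id}+E)^{-\frac12}\exp\big(\tfrac12\zeta^{\mathsf T}M\zeta\big),\qquad M=\mathrm{Id}-(\mathrm{Id}+E)^{-1},
\]
is, for real $E$, the density with respect to $\gamma$ of the centered Gaussian law of covariance $\mathrm{Id}+E$.

Now let $z$ be complex, and let the off-diagonal entries of $t$ be complex of modulus at most $c_0N^{-1/2}$. If $c_0$ is small, then $\|E\|_{\mathrm{HS}}\leq\frac1{10}$, and
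\[
\int|q_E|^2\dx\gamma=|\det(\mathrm{Id}+E)|^{-1}\det(\mathrm{Id}-2\operatorname{Re}M)^{-\frac12}=\exp O(\|E\|_{\mathrm{HS}}^2),
\]
since the terms linear in $E$ cancel in the logarithm. So $\Psi_\cJ$ is holomorphic on this polydisc, and it is bounded by $C$ by H\"older's inequality. Cauchy's estimate in $t$ gives $|\cK(z)|\leq CN^C$.

\paragraph*{Step 3: Summing the coefficients.}
By Cauchy's estimate in $z$, the coefficient of $z^\Gamma$ is at most $CN^C(\rho/2c_0)^\Gamma$, and $\rho_{II'}/2c_0\leq\frac12$. If $\Gamma$ is $4$-edge-connected, so is the graph with multiplicities $\min(\Gamma_{II'},4)$. Summing geometric series at $z=1$ gives the first bound. A $4$-edge-connected graph on $p$ vertices has at least $2p$ edges, with equality exactly when it is $4$-regular. This gives the second bound.
\end{proof}

\section{Local expansions of spherical harmonics}\label{s:local}

To use Proposition~\ref{prop:dec}, we attach to each point of $S_R$ a Gaussian space of small dimension. We show that the spaces of distant points are nearly orthogonal, and that each space nearly determines the field around its point.

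\subsection{Angular coefficients and their correlations}

For $x,y\in S_R$, we write
\[
r=\dist(x,y),\qquad \tilde r=R\sin(r/R),\qquad \delta(x,y)=1+\min(r,\pi R-r).
\]
The function $\delta$ satisfies the triangle inequality, and it is comparable to $\tilde r$ when $\delta\geq2$. If $y\neq\pm x$, let $u_{xy}\in T_xS_R$ be the unit vector pointing towards $y$. Set $b=(2\pi)^\lambda/s_{d-1}$.

Infinitesimal rotations act on harmonics of degree $\ell$ with norm $O(\ell)$. Hence each derivative of $f$ on $S_R$ has bounded variance. By the Mehler--Heine formula~\cite[Theorem~8.1.1]{Sze}, the covariance of $f^x$ converges to that of $f_\infty$, locally uniformly and therefore with all derivatives.

Let $(Y_\alpha)$ be an orthonormal basis of $L^2(\sigma;\R^k)$ made of spherical harmonics, and let $|\alpha|$ be the degree of $Y_\alpha$. Separation of variables gives
\[
f^x(r\omega)=\sum_{|\alpha|\leq\ell}\xi^x_\alpha\,g_{\ell,|\alpha|}(r)Y_\alpha(\omega),\qquad f_\infty(r\omega)=\sum_\alpha\xi_\alpha\,g_{\infty,|\alpha|}(r)Y_\alpha(\omega),
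\]
where, in each sum, the coefficients are independent standard Gaussian variables. The $g_{\infty,j}$ are normalized Bessel functions, defined by $\int e^{\ii r u\cdot\omega}Y_\alpha(u)\dx\sigma(u)=\ii^{|\alpha|}g_{\infty,|\alpha|}(r)Y_\alpha(\omega)$. Thus the coordinates of a plane wave in the basis $(g_{\infty,|\alpha|}Y_\alpha)$ are
\[
e_{u,z}(\alpha)=\ii^{|\alpha|}\,Y_\alpha(u)\cdot z .
\]
They grow polynomially in $|\alpha|$, as do their derivatives in $u$. Since the covariances converge, we can choose signs so that $g_{\ell,|\alpha|}Y_\alpha\to g_{\infty,|\alpha|}Y_\alpha$ smoothly on compact sets. The function $v=\tilde r^\lambda g_{\ell,j}$ solves
\begin{equation}\label{eq:ode}
v''+v=\frac{(j+\lambda)(j+\lambda-1)}{\tilde r^2}\,v .
\end{equation}

The covariance function of each component of $f$ is $g_{\ell,0}$. By~\cite[Theorem~8.21.13]{Sze}, for $\delta\geq2$,
\begin{equation}\label{eq:hilb}
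\tilde r^\lambda g_{\ell,0}(r)=2b\cos(r-\lambda\pi/2)+O(\delta^{-1}).
\end{equation}
By~\eqref{eq:ode}, the second derivative of the remainder is $O(\delta^{-1})$, and then so is its first derivative. In particular, the covariance between $(f,\nabla f)$ at $x$ and at $y$ is $O(\delta(x,y)^{-\lambda})$. Expanding the distance to first order, we also get, for $\eta$ and $\eta'$ in a fixed bounded set and $\delta$ large,
\begin{equation}\label{eq:far}
\Cov\big(f^x(\eta),f^y(\eta')\big)=2b\,\tilde r^{-\lambda}\Big(\cos\big(r-\tfrac{\lambda\pi}2-u_{xy}\cdot\eta-u_{yx}\cdot\eta'\big)+O(\delta^{-1})\Big)\mathrm{Id}.
\end{equation}
This estimate can be differentiated once in $\eta$ and once in $\eta'$.

\begin{lem}[Correlations of the coefficients]\label{lem:coef}
We have $|\E[\xi^x_\alpha\xi^y_{\alpha'}]|\leq C(1+|\alpha|+|\alpha'|)^C\delta(x,y)^{-\lambda}$. For fixed $\alpha$ and $\alpha'$, as $\delta(x,y)\to\infty$,
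\[
\E[\xi^x_\alpha\xi^y_{\alpha'}]=b\,\tilde r^{-\lambda}\Big(\sum_\pm e^{\mp\ii(r-\lambda\pi/2)}\sum_ze_{\pm u_{xy},z}(\alpha)\,e_{\pm u_{yx},z}(\alpha')+o(1)\Big),
\]
where $z$ ranges over the standard basis of $\R^k$.
\end{lem}

\begin{proof}
Let $j=|\alpha|$, $T=(j+d)^2$ and $v=\tilde r^\lambda g_{\ell,j}$. We may assume that $T^d\leq cR$ for a small $c$, and likewise for $\alpha'$. Otherwise the first bound follows from $|\E[\xi^x_\alpha\xi^y_{\alpha'}]|\leq1$ and $\delta\leq CR$.

The mean square of $g_{\ell,j}Y_\alpha$ on $S_R$ is the inverse of the dimension of the eigenspace, which has order $R^{d-1}$. Hence $\int_0^{\pi R}v^2$ has order $R$. Since $f$ has unit variance, $|g_{\ell,j}|\leq1$, so the two end intervals of length $T$ contribute at most $2T^d$. By~\eqref{eq:ode}, the energy $\mathcal E=v^2+v'^2$ satisfies $|\mathcal E'|\leq T\tilde r^{-2}\mathcal E$. It therefore varies by a bounded factor on $[T,\pi R-T]$. It follows that $\mathcal E(T)\geq c$.

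Let $U(r)=\tilde r^\lambda\int f^x(r\omega)\cdot Y_\alpha(\omega)\dx\sigma(\omega)$, which equals $\xi^x_\alpha v(r)$. Then
\begin{equation}\label{eq:read}
\xi^x_\alpha=\frac{v(T)U(T)+v'(T)U'(T)}{\mathcal E(T)} .
\end{equation}
So $\xi^x_\alpha$ is the integral of $(f,\nabla f)$ against a measure of mass $O(T^\lambda)$, supported at distance $T$ from $x$. This proves the first bound.

If $\delta\to\infty$, then $\ell\to\infty$. For fixed $\alpha$, the linear form~\eqref{eq:read} converges to its Euclidean analogue, which maps $e_{u,z}$ to $e_{u,z}(\alpha)$. Applying these forms to~\eqref{eq:far} proves the second claim.
\end{proof}

\subsection{Finite-dimensional approximation}\label{ss:approx}

We write $F(x)=F_\ell(f^x)$. Since $f(-x)=(-1)^\ell f(x)$, Hypothesis (Inv) gives $F(-x)=F(x)$. Let $H_n(y)$ be the span of the $\xi^y_\alpha$ with $|\alpha|\leq n$. It has dimension $O(n^{d-1})$, and $H_n(-y)=H_n(y)$.

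\begin{lem}[Approximation by few coefficients]\label{lem:approx}
For all $q,m\geq1$ there is $C_{q,m}$ such that, if $\delta(x,y)\leq t$,
\[
\big\|F(x)-\E[F(x)\mid H_{t^2}(y)]\big\|_q\leq C_{q,m}t^{-m}.
\]
\end{lem}

\begin{proof}
Let $f_>$ be the sum of the terms with $|\alpha|>t^2$ in the expansion of $f$ around $y$. Let $\Delta_\omega$ be the angular Laplacian around $y$. It is a sum of squares of infinitesimal rotations fixing $\pm y$. At distance at most $2$ from $x$, these vector fields and their derivatives are $O(t)$. Moreover, $\Delta_\omega$ multiplies the term of index $\alpha$ by $-|\alpha|(|\alpha|+d-2)$. Hence, for any fixed derivative $\partial$ taken at distance at most $2$ from $x$,
\[
\E|\partial f_>|^2\leq t^{-8m}\,\E|\partial\Delta_\omega^mf|^2\leq C_mt^{-4m}.
\]
By Sobolev's inequality, $\E\|f_>^x\|_{\cC^2(\B)}=O(t^{-m})$ for every $m$.

Let $\tilde f$ be obtained from $f$ by replacing $f_>$ with an independent copy. The norm to be estimated is at most $\|F_\ell(f^x)-F_\ell(\tilde f^x)\|_q$. By (Stab) with $\epsilon=t^{-m/2}$, this difference is $O(t^{-cm})$ outside an event of probability $O(t^{-cm})$. On that event we use (Mom) and H\"older's inequality. Since $m$ is arbitrary, the lemma follows.
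\end{proof}

Fix $o\in S_R$, and couple all the fields by setting $\xi^o_\alpha=\xi_\alpha$. The convergence of the radial functions and the bound on $f_>$ show that $f^o\to f_\infty$ in probability, smoothly on compact sets. By (Lim) and (Mom), for all $y\in\R^d$ and $q\geq1$,
\begin{equation}\label{eq:conv}
F(\exp_oy)\longrightarrow F_\infty^y:=F_\infty(f_\infty(y+\cdot))\quad\text{in }L^q .
\end{equation}

Let $\Lambda^\ell(\alpha_1,\dots,\alpha_4)$ be the coordinates of $\Lambda_4(F(x))$ in the basis $(\xi^x_\alpha)$. They do not depend on $x$. By Lemma~\ref{lem:approx} with $y=x$, for every $m$,
\begin{equation}\label{eq:decay}
|\Lambda^\ell(\alpha_1,\dots,\alpha_4)|\leq C_m(1+\max_i|\alpha_i|)^{-m}.
\end{equation}
By~\eqref{eq:conv} they converge to the coordinates of $\Lambda_4(F^0_\infty)$. By the Cameron--Martin formula, this tensor is the form $\Lambda$ of Section~\ref{ss:general}. Its coordinates satisfy~\eqref{eq:decay}, so it can be evaluated on plane waves by summing in coordinates. This defines the kernel $a$ and shows that it is smooth. It is $O(d)$-invariant by (Inv). If $\tau$ denotes transposition in $\Herm_k$, then $E_{-u}[M]$ and $E_u[\tau M]$ agree up to the order of the factors. Therefore
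\begin{equation}\label{eq:tau}
a(-u,v)=\tau a(u,v),\qquad a(u,-v)=a(u,v)\tau .
\end{equation}

\section{Estimates for the reduced cumulant density}\label{s:bounds}

We now bound $\cK(\ux)=\cK(F(x_1),\dots,F(x_p))$ for $\ux\in S_R^p$, and compare it with $\cK_4(\ux)$, defined in the same way. Write $\delta_{ij}=\delta(x_i,x_j)$, and similarly $r_{ij}$, $\tilde r_{ij}$ and $u_{ij}$. Let $D=\max_{i\neq j}\delta_{ij}$ and $D_*=\min_{i\neq j}\delta_{ij}$. Let $t_1\geq\dots\geq t_{p-1}$ be the edge lengths of a minimal spanning tree for $(\delta_{ij})$, so that $t_1\geq D/p$ and $t_{p-1}=D_*$. Our majorant is
\[
w(\ux)=(D\,t_1\cdots t_{p-1})^{1-d}\geq D^{-p(d-1)} .
\]

\begin{lem}[Power counting]\label{lem:power}
If $G$ is $4$-edge-connected, then $\prod_{i<j}\delta_{ij}^{-\lambda G_{ij}}\leq Cw(\ux)$. For all $x_1\in S_R$, $s\geq1$ and $\vartheta\in(0,1]$,
\[
\int_{s\leq D\leq es,\ D_*\leq\vartheta D}w(\ux)\dx x_2\cdots\mathrm dx_p\leq C\vartheta s^{p-d}.
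\]
\end{lem}

\begin{proof}
Removing the $m$ longest edges of the tree leaves $m+1$ groups of points, at mutual distance at least $t_m$. At least four edges of $G$ leave each group. So $G$ has at least $2m+2$ edges of length at least $t_m$. Ordering the edges by length bounds the product by $t_1^{-4\lambda}\prod_{m\geq2}t_m^{-2\lambda}\leq Cw(\ux)$.

For the integral, fix the tree and its shortest edge, and integrate leaf by leaf. We use $\int_{\delta(x,y)\leq T}\delta(x,y)^{1-d}\dx y\leq CT$, with $T=\vartheta es$ for the shortest edge and $T=es$ for the others. The result is at most $Cs^{1-d}\cdot\vartheta s\cdot s^{p-2}$.
\end{proof}

\begin{prop}[Key estimate]\label{prop:key}
For every $\epsilon>0$, we have $|\cK(\ux)|\leq C_\epsilon D^\epsilon w(\ux)$ and $|\cK_4(\ux)|\leq Cw(\ux)$. There is $c\in(0,1)$ such that, for all $x_1\in S_R$ and $s\geq1$,
\begin{equation}\label{eq:K4}
\int_{s\leq D\leq es}|\cK(\ux)-\cK_4(\ux)|\dx x_2\cdots\mathrm dx_p\leq Cs^{p-d-c}.
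\end{equation}
\end{prop}

\begin{proof}
Both forms are bounded, by (Mom), so we may assume that $D$ is large. The bound on $\cK_4$ follows by writing each contraction in the bases $(\xi^{x_i}_\alpha)$ and using~\eqref{eq:decay}, Lemma~\ref{lem:coef} and Lemma~\ref{lem:power}.

\paragraph*{Step 1: Choosing clusters.}
Let $L\geq2$ be a large constant and let $\eta>0$ be small. For $0\leq j\leq p$, join two indices when their distance is at most $D^{\eta L^j}$, and take the connected components. These $p+1$ partitions are nested, so two consecutive ones coincide. We obtain a partition $\cI$ and a number $t\in[D^\eta,D^{\eta L^p}]$ such that each block has diameter at most $pt$, and distinct blocks are at distance more than $t^L$. If $\eta L^p<1$, there are at least two blocks. Choose a point $x_I$ in each block, and let $H_I=H_{(pt)^2}(x_I)$.

\paragraph*{Step 2: The bound on $\cK$.}
For $i\in I$, replace $F(x_i)$ by $\E[F(x_i)\mid H_I]$. By Lemmas~\ref{lem:finite} and~\ref{lem:approx}, this changes $\cK(\ux)$ by $O(D^{-m})$ for every $m$, which is negligible compared with $w(\ux)$. By Lemma~\ref{lem:coef}, we may take $\rho_{II'}=Ct^{C_1}\delta(x_I,x_{I'})^{-\lambda}$, where $C_1$ depends neither on $L$ nor on $\eta$. We fix $L$ with $\lambda L>C_1$, so that $\rho_{II'}\leq c_0$ for $D$ large. Proposition~\ref{prop:dec} gives the bound
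\[
Ct^C\prod_{\{I,I'\}}\delta(x_I,x_{I'})^{-\lambda\Gamma_{II'}}
\]
for some $4$-edge-connected graph $\Gamma$ on $\cI$. Draw $\Gamma$ on the points $x_I$, and join every other point of $I$ to $x_I$ by four edges. The resulting graph is $4$-edge-connected, and the new edges have length at most $pt$. By Lemma~\ref{lem:power}, the bound is at most $Ct^Cw(\ux)$. It remains to choose $\eta$ so that $t^C\leq D^\epsilon$.

\paragraph*{Step 3: Comparison with $\cK_4$.}
Let $\eta>0$ be a new small parameter. If $D_*>D^{1-\eta}$, condition each $F(x_i)$ on $H_{D^{2\eta}}(x_i)$, again with a negligible error. We can then take $\rho_{ij}=CD^{C\eta-\lambda}$. The second part of Proposition~\ref{prop:dec} gives
\[
|\cK(\ux)-\cK_4(\ux)|\leq CD^{C\eta-\lambda(2p+1)}\leq CD^{-p(d-1)-\frac14}
\]
for $\eta$ small, since $\lambda\geq\frac12$. This region contributes $O(s^{p-d-1/4})$ to~\eqref{eq:K4}. If $D_*\leq D^{1-\eta}$, we use the two pointwise bounds with $\epsilon=\eta/2$. By Lemma~\ref{lem:power} with $\vartheta=s^{-\eta}$, this region contributes $O(s^{p-d-\eta/2})$.
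\end{proof}

\section{Proof of Theorem~\ref{thm:main}: the three regimes}\label{s:main}

By Proposition~\ref{prop:ward}, the continuity of $\cK$ and rotation invariance,
\begin{equation}\label{eq:start}
\kappa_p(X_\ell)=\int_{S_R^p}\cK(\ux)\dx\ux=2^{p-1}s_dR^d\int_{(S_R^+)^{p-1}}\cK(o,x_2,\dots,x_p)\dx x_2\cdots\mathrm dx_p .
\end{equation}
Here $S_R^+$ is the hemisphere centered at $o$, and we used $F(-x)=F(x)$. We evaluate this integral in each regime, and then prove the positivity statement.

\subsection{Orders below the dimension}

Let $p<d$. By Proposition~\ref{prop:key} with $\epsilon=\frac12$ and Lemma~\ref{lem:power}, the region $D\geq s$ contributes $O(s^{-1/2})$ to the last integral in~\eqref{eq:start}, uniformly in $\ell$. On the region $D\leq s$, we use exponential coordinates at $o$. The integrand is bounded, and it converges pointwise by~\eqref{eq:conv}. Hence $R^{-d}\kappa_p(X_\ell)$ converges to
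\begin{equation}\label{eq:gamma}
\gamma_p=2^{p-1}s_d\int_{(\R^d)^{p-1}}\cK(F_\infty^0,F_\infty^{y_2},\dots,F_\infty^{y_p})\dx y_2\cdots\mathrm dy_p .
\end{equation}
This integral converges absolutely, by Fatou's lemma.

\subsection{Reduction to doubled cycles}

Let $p\geq d$. By~\eqref{eq:K4}, replacing $\cK$ with $\cK_4$ in~\eqref{eq:start} creates an error $O(R^d+R^{p-c})=o(L_p(R))$. With indices taken modulo $p$, set
\[
\Xi(\ux)=\Tr\Big(\prod_{i=1}^pa(-u_{i,i-1},u_{i,i+1})\Big)\prod_{i=1}^p\tilde r_{i,i+1}^{\,1-d}.
\]
We use the same notation on the unit sphere, and on $\R^d$, where $\tilde r=r$.

\begin{lem}[Far-field expansion]\label{lem:far}
Fix $\vartheta>0$. As $D\to\infty$ with $D_*\geq\vartheta D$, we have uniformly
\[
\cK_4(\ux)=\sum_me^{\ii\sum_{i<j}m_{ij}r_{ij}}\,\Psi_m(\ux)+o(D^{-p(d-1)}).
\]
The sum is over finitely many integer arrays $m$. Each $\Psi_m$ is a sum, over $4$-regular graphs $G$, of $\prod\tilde r_{ij}^{-\lambda G_{ij}}$ times a fixed smooth function of the directions $u_{ij}$. If $p=2$, then $\Psi_0=\frac14b^4\,\Xi$. If $p\geq3$, then $\Psi_0$ is the sum of $b^{2p}\,\Xi$ over the $(p-1)!/2$ ways of arranging the points in an unoriented cycle.
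\end{lem}

\begin{proof}
Write each contraction in coordinates and insert the asymptotics of Lemma~\ref{lem:coef}. By~\eqref{eq:decay} and the first bound of that lemma, dominated convergence applies to the sum over the indices, and $\Lambda^\ell$ can be replaced by $\Lambda$. Each edge now carries a sign, and each vertex carries $\Lambda$ evaluated on four plane waves. This gives the expansion.

A term has $m=0$ when each pair of vertices is joined by as many positive edges as negative ones. All multiplicities are then even. For $p\geq3$, a connected $4$-regular graph with this property is a cycle with doubled edges. For a doubled edge $\{i,j\}$, the two choices of signs cancel the factor $1/2!$. Up to the order of the factors at each vertex, the edge contributes $b^2\tilde r_{ij}^{1-d}$ times
\[
\sum_{z,z'}E_{u_{ij}}[z{z'}^*]\otimes E_{-u_{ji}}[z'z^*]=\sum_ME_{u_{ij}}[M]\otimes E_{-u_{ji}}[M],
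\]
where $M$ ranges over an orthonormal basis of $\Herm_k$. Contracting around the cycle gives $b^{2p}\,\Xi$. For $p=2$ there is one quadruple edge, with coefficient $\binom42/4!=\frac14$, and we conclude in the same way using~\eqref{eq:tau}.
\end{proof}

\begin{rem}[Oscillating terms]\label{rem:osc}
The gradient of $\sum m_{ij}r_{ij}$ with respect to $x_i$ is $-\sum_jm_{ij}u_{ij}$. If $m_{ij}\neq0$, its vanishing determines $u_{ij}$ from the other points, which confines $x_j$ to a null set. So for $m\neq0$ the phase has non-zero gradient almost everywhere, on the sphere and on $\R^d$. It follows that the terms with $m\neq0$ integrate to $o(1)$ in both scaling limits below. Indeed, we approximate the limiting amplitude in $L^1$ by a smooth function, compactly supported where this gradient is non-zero, and integrate by parts.
\end{rem}

We also need a factorization of $a$. The operator $A$ preserves the harmonics of each degree $j$ on $\S^{d-1}$. Since $a$ is smooth, its norm on them decays faster than any power of $j$. So $|A|^{1/2}$ has a smooth kernel too, and we can write $|A|^{1/2}h=\int\Phi(v)h(v)\dx\sigma(v)$. Here $\Phi(v):\Herm_k\to L^2(\sigma;\Herm_k)$ is smooth in $v$. With $\Sigma=\operatorname{sign}(A)$, and using~\eqref{eq:tau}, we have
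\begin{equation}\label{eq:factor}
a(u,v)=\Phi(u)^*\Sigma\Phi(v),\qquad\Phi(-v)=\Phi(v)\tau .
\end{equation}

\subsection{Orders above the dimension}

Let $p>d$. By Lemma~\ref{lem:power}, the configurations with $D\leq\vartheta R$ or $D_*\leq\vartheta D$ contribute $O(\vartheta R^p)$ to $\int\cK_4$. On the other configurations we apply Lemma~\ref{lem:far}, rescale to the unit sphere, and use Remark~\ref{rem:osc}. Letting $\vartheta\to0$, we obtain
\begin{equation}\label{eq:above}
R^{-p}\kappa_p(X_\ell)\longrightarrow\frac{(p-1)!}{2}\,b^{2p}\int_{(\S^d)^p}\Xi(\ux)\dx\ux .
\end{equation}
The integral converges absolutely, by Lemma~\ref{lem:power} applied to a doubled cycle.

Consider $\cT=|A|^{1/2}\Pi|A|^{1/2}$ as an integral operator on $\S^d$ with an operator-valued kernel. The map $(\theta,v)\mapsto y=\exp_x(\theta v)$, for $\theta\in(0,2\pi)$, covers the sphere twice, with $\mathrm dy=s_{d-1}|\sin\theta|^{d-1}\dx\theta\dx\sigma(v)$. By~\eqref{eq:factor} the two sheets contribute equally, so
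\[
\cT(x,y)=\frac{\Phi(u_{xy})\Phi(-u_{yx})^*}{\pi s_{d-1}\sin^{d-1}\dist(x,y)} .
\]
The part of this kernel where $\sin\dist(x,y)\in(2^{-j-1},2^{-j}]$ has operator norm $O(2^{-j})$, by Schur's test, and squared Hilbert--Schmidt norm $O(2^{j(d-2)})$. Its Schatten $p$-norm is therefore $O(2^{-j(p-d)/p})$, which is summable. Hence $\cT$ lies in the Schatten class of order $p$, and so does $\cA=\Pi|A|^{1/2}\Sigma|A|^{1/2}\Pi$. Computing the trace for finitely many parts and passing to the limit gives
\[
\Tr(\cA^p)=\Tr\big((\Sigma\cT)^p\big)=(\pi s_{d-1})^{-p}\int_{(\S^d)^p}\Xi(\ux)\dx\ux .
\]
Since $\pi s_{d-1}b^2=(2\pi)^d/(2s_{d-1})$, Equation~\eqref{eq:above} is the third assertion of the theorem.

\subsection{The critical order}

Let $p=d$. On $\R^d$, the measure $\Xi(0,y_2,\dots,y_d)\dx y$ is then invariant under dilations. Let
\[
\mathcal L=\int_{1\leq\diam\{0,y_2,\dots,y_d\}\leq e}\Xi(0,y_2,\dots,y_d)\dx y .
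\]
This integral converges absolutely, by the proof of Lemma~\ref{lem:power}.

\paragraph*{Step 1: Summing over the scales.}
Split the last integral in~\eqref{eq:start}, with $\cK_4$ in place of $\cK$, into $\log R+O(1)$ shells $\{s\leq D<es\}$. Each shell contributes $O(1)$, and its part where $D_*\leq\vartheta D$ contributes $O(\vartheta)$. Suppose that $s\to\infty$ and $s/R\to0$, and write $x_i=\exp_o(sy_i)$. Away from the diagonals, $r_{ij}/s$ and $\tilde r_{ij}/s$ converge smoothly to $|y_i-y_j|$. By Lemma~\ref{lem:far} and Remark~\ref{rem:osc}, the contribution of the shell tends to $\epsilon_d(d-1)!\,b^{2d}\mathcal L$. Averaging over the shells, we get
\begin{equation}\label{eq:critical}
\frac{\kappa_d(X_\ell)}{R^d\log R}\longrightarrow2^{d-1}s_d\,\epsilon_d(d-1)!\,b^{2d}\mathcal L .
\end{equation}

\paragraph*{Step 2: Computing $\mathcal L$.}
For $T>1$ and $y\in\R^d\setminus\{0\}$, let
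\[
K_T(y)=\big(e^{-|y|^2/T^2}-e^{-|y|^2}\big)\,|y|^{1-d}\,\Phi\big(\tfrac y{|y|}\big)\Phi\big(\tfrac y{|y|}\big)^* .
\]
This function is even. Let $I_T$ be the trace of the $d$-fold convolution of $\Sigma K_T$, evaluated at $0$. It is the integral of $\Xi$ with a cut-off on each edge of the cycle. The shell of diameter about $s$ contributes $\mathcal L+o(1)$ if $1\ll s\ll T$, and it always contributes $O(\min(s^2,e^{-cs^2/T^2}))$. Hence $I_T=\mathcal L\log T+o(\log T)$.

In polar coordinates, we find $\widehat K_T(\zeta)=TQ(T\zeta)-Q(\zeta)$, where
\[
Q(\zeta)=\frac{\sqrt\pi}{2}s_{d-1}\int e^{-(u\cdot\zeta)^2/4}\,\Phi(u)\Phi(u)^*\dx\sigma(u).
\]
In trace norm, $Q$ is bounded and $Q(\zeta)=\pi s_{d-2}|\zeta|^{-1}Q_0(\zeta)+O(|\zeta|^{-2})$ at infinity. Here $Q_0(\zeta)$ is the average of $\Phi\Phi^*$ over the equator orthogonal to $\zeta$. By~\eqref{eq:factor}, $\Tr((\Sigma Q_0(\zeta))^d)=\Tr(A_0^d)$. Fourier inversion gives
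\[
I_T=(2\pi)^{-d}\int\Tr\big((\Sigma\widehat K_T(\zeta))^d\big)\dx\zeta .
\]
The regions $|\zeta|\leq1/T$ and $|\zeta|\geq1$ contribute $O(1)$, since $\widehat K_T$ is respectively $O(T)$ and $O(|\zeta|^{-2})$ there. The remaining region contributes $(2\pi)^{-d}s_{d-1}(\pi s_{d-2})^d\Tr(A_0^d)\log T+O(1)$. Thus
\[
\mathcal L=s_{d-1}(s_{d-2}/2)^d\Tr(A_0^d).
\]
We insert this in~\eqref{eq:critical} and use $(d-1)!\,s_ds_{d-1}=2(2\pi)^d$. The limit is $\epsilon_d(2\pi b^2s_{d-2})^d\Tr(A_0^d)$, which is the second assertion.

\subsection{Positivity of the even cumulants}\label{ss:positive}

Assume that $A_0\neq0$. If $d$ is even, then $\Tr(A_0^d)>0$. By continuity, there are $u\neq\pm v$ and $M,N\in\Herm_k$ such that $\langle M,a(u,v)N\rangle>0$.

Take the two oriented great circles through a point $x$ with directions $u$ and $v$. Let $\varphi_1,\varphi_2\geq0$ be flow-invariant bump functions concentrated near them. The circles meet only at $\pm x$, with the same angle at both points. Hence $\langle\varphi_1M,\cA(\varphi_2N)\rangle>0$ if the bumps are narrow. So $\cA\neq0$, and $\Tr(\cA^p)>0$ for even $p>d$.

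It remains to show that $\gamma_2>0$ when $d\geq3$. The variance of $X_\ell$ is at least that of its fourth chaos, which is $\int_{S_R^2}\cK_4$. As for~\eqref{eq:gamma}, the latter is $2s_dR^d(\int_{\R^d}\psi+o(1))$, where $\psi(y)=\cK_4(F^0_\infty,F^y_\infty)$ is integrable. Translations act diagonally on plane waves, so
\[
\psi(y)=\frac1{24}\int e^{\ii(u_1+\dots+u_4)\cdot y}\sum_{z_1,\dots,z_4}|\Lambda(e_{u_1,z_1}\otimes\dots\otimes e_{u_4,z_4})|^2\dx\sigma^{\otimes4}.
\]
Thus $\psi$ is the Fourier transform of a positive measure $\mu$. This measure has a continuous density, whose value at $0$ is $(2\pi)^{-d}\int\psi$. The sum of squares is positive near $(u,-u,v,-v)$. The map $(u_i)\mapsto\sum u_i$ is a submersion there, because $u^\perp+v^\perp=\R^d$. Hence $\mu(\epsilon\B)\geq c\epsilon^d$ for small $\epsilon$, and $\int\psi>0$. This completes the proof of Theorem~\ref{thm:main}.\qed

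\section{The case of zero sets and critical points}\label{s:examples}

This section proves Theorem~\ref{thm:examples}. We first check the four hypotheses, and then compute the response kernels from the one-point Kac--Rice formula.

\subsection{Checking the hypotheses}

We combine quantitative transversality, as in~\cite{NS}, with approximation by polynomials of low degree, as in~\cite{DL}. Finiteness of moments for fields with non-degenerate jets was obtained by interpolation in~\cite{GS}.

Given $h\in\cC^2(\B,\R^k)$, let $g=h$ for zero sets and $g=\nabla h$ for critical points. Let $Z(h)=g^{-1}(0)$. Fix a smooth radial function $\chi\geq0$, non-zero and supported in $\frac12\B$. If $0$ is a regular value of $g$ on $\B$, we set $F_\ell(h)=\int_{Z(h)}\chi\big/\int_\B\chi$, and otherwise we set $F_\ell(h)=0$. Both integrals refer to the metric of $S_R$ in exponential coordinates, or to the Euclidean metric if $\ell=\infty$. Hypothesis (Inv) is clear.

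\paragraph*{Step 1: Transversality.}
Let $h=f^x$, let $\varsigma(\cdot)$ denote the least singular value, and set
\[
\Delta=\min_\B\big(|g|+\varsigma(\nabla g)\big),\qquad M=1+\|f^x\|_{\cC^3(2\B)} .
\]
The moments of $M$ are bounded uniformly in $\ell$. We claim that, at each point of $2\B$,
\begin{equation}\label{eq:small}
\P\big(|g|+\varsigma(\nabla g)\leq\epsilon\big)\leq C\epsilon^{d+1}.
\end{equation}
We may use covariant derivatives, which changes the sum by a bounded factor. Then $g$ and $\nabla g$ are independent, because the geodesic symmetry at the point preserves one and changes the sign of the other. For zero sets, $\nabla g$ is a $k\times d$ matrix with independent Gaussian entries, and the probability is $O(\epsilon^k\epsilon^{d-k+1})$. For critical points, the Hessian is the sum of its traceless part and an independent non-degenerate scalar matrix, and the probability is $O(\epsilon^d\epsilon)$. This proves~\eqref{eq:small}.

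If $\Delta\leq\epsilon\leq1$ and $M\leq M_0$, then $|g|+\varsigma(\nabla g)\leq CM_0\epsilon$ on a ball of radius $\epsilon$. By~\eqref{eq:small} and Markov's inequality, this has probability $O(M_0^{d+1}\epsilon)$. Taking $M_0=\epsilon^{-1/(2d+2)}$ gives $\P(\Delta\leq\epsilon)\leq C\sqrt\epsilon$. So $\Theta=2+M/\Delta$ satisfies $\P(\Theta>t)\leq Ct^{-c}$. The same argument applies to $f_\infty$. In particular, the zero set is almost surely regular, and by Fubini's theorem $X_\ell$ is its volume or its cardinality.

\paragraph*{Step 2: Perturbation.}
Let $V$ be the volume of $Z(f^x)\cap\frac34\B$. Suppose that $\|h-f^x\|_{\cC^2(\B)}\leq\epsilon\leq\Theta^{-C_2}$, with $C_2$ large. By the quantitative implicit function theorem, near $\frac34\B$ the set $Z(h)$ is a normal graph over $Z(f^x)$, of $\cC^1$ norm at most $\Theta^C\epsilon$. Hence
\begin{equation}\label{eq:pert}
|F_\ell(h)-F_\ell(f^x)|\leq\Theta^C\epsilon V,\qquad V\leq2\operatorname{Vol}(Z(h)).
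\end{equation}
The same description around $f_\infty$, together with the convergence of the metrics, proves (Lim).

\paragraph*{Step 3: Moments.}
Along a geodesic, $f$ is a stationary process with frequencies in $[-1,1]$. So the homogeneous Taylor term $P_n$ of degree $n$ of $f^x$ satisfies $\E\|P_n\|_{L^2(\sigma)}^2\leq k/n!^2$. We also have $\|P_n\|_{\cC^2(\B)}\leq C(1+n)^C\|P_n\|_{L^2(\sigma)}$. Thus the Taylor polynomial $h_n$ of degree $n$ satisfies $\|h_n-f^x\|_{\cC^2(\B)}\leq2^{-n}M'$ for all $n$, where $\E M'\leq C$.

We can therefore apply~\eqref{eq:pert} to $h_n$, for some $n\leq C\log(\Theta+M')$. By Crofton's formula and B\'ezout's theorem, the regular set $Z(h_n)$ has volume $O(n^d)$. Hence $V\leq C\log^d(\Theta+M')$, and all moments of $V$ are uniformly bounded. This proves (Mom). Hypothesis (Stab) now follows from~\eqref{eq:pert} and the tail bound on $\Theta$.

\subsection{Computing the response kernels}

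By the Kac--Rice formula~\cite[Chapter~6]{AW}, $\E F_\infty(f_\infty+h)$ is the $\chi$-average of $\varrho(j^2_yh)$. Here $j^2_yh$ is the $2$-jet of $h$ at $y$, and $\varrho$ is a smooth function whose derivatives grow at most polynomially. Thus $\Lambda$ is the $\chi$-average of the fourth differential of $\varrho$ at $0$, applied to jets. This remains true for plane waves, whose angular expansions converge in $\cC^2(\B)$.

Let $q:\S^{d-1}\to\Herm_k$ be smooth and satisfy $q(-u)=\tau q(u)$. For small $t$, let $\nu(tq)$ be the Kac--Rice density of the stationary field with spectral measure $(\mathrm{Id}+tq)\sigma$, and set $\nu_0=\nu(0)$. If $tq\geq0$ with $t>0$, this field is $f_\infty+\sqrt t\,f'$, where $f'$ is independent of $f_\infty$ and has covariance $\int E_u[q(u)]\dx\sigma(u)$. So $\nu(tq)=\E\varrho(\sqrt t\,j^2_0f')$, and Wick's formula gives
\begin{equation}\label{eq:hess}
\langle q,Aq\rangle=4\,\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\nu(tq).
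\end{equation}
Both sides are quadratic in $q$, so~\eqref{eq:hess} holds without the sign condition. By~\eqref{eq:tau}, it determines $a$.

Let $k=1$. The density $\nu$ is unchanged when the spectral measure is rotated or multiplied by a constant. Hence its first derivative at $0$ vanishes, and $A$ kills the constants. If $S$ is symmetric and traceless and $q(u)=u\cdot Su$, then $\int q^2\dx\sigma=\frac{2\Tr S^2}{d(d+2)}$, and the gradient of the field has covariance $\frac1d(\mathrm{Id}+\frac{2t}{d+2}S)$.

\paragraph*{Hypersurfaces.}
Here $\nu_0=s_{d-1}/(\sqrt d\,s_d)$, and $\nu$ depends only on the spectral moments of order at most $2$. So $a$ is a multiple of $(u\cdot v)^2-\frac1d$. For $q(u)=u\cdot Su$,
\[
\frac{\nu(tq)}{\nu_0}=\int\Big(1+\frac{2t\,q}{d+2}\Big)^{1/2}\dx\sigma=1-\frac{t^2\Tr S^2}{d(d+2)^3}+O(t^3).
\]
Since $\iint(u\cdot v)^2q(u)q(v)\dx\sigma\dx\sigma=\frac{4\Tr S^2}{d^2(d+2)^2}$, Equation~\eqref{eq:hess} gives~\eqref{eq:avol}. In particular, $A_0\neq0$.

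\paragraph*{Higher codimension.}
Let $k\geq2$, and let $M\neq0$ be a purely imaginary Hermitian matrix. By~\eqref{eq:tau}, $\langle M,a(u,v)M\rangle$ is odd in $u$. As $\nu$ involves only moments of order at most $2$, this function is a multiple of $u\cdot v$. The perturbation $q(u)=u_1M$ preserves the law of the value of the field and the law of its differential, but correlates the two. So the conditional covariance of the differential decreases by $t^2$ times a non-zero non-negative matrix. By $O(d)\times O(k)$ invariance and homogeneity, the derivative of the expected Jacobian with respect to this covariance is a positive multiple of the trace. Hence $\langle q,Aq\rangle<0$. It follows that $a(u,u)\neq0$ and $A_0\neq0$.

\paragraph*{Critical points.}
The law of the Hessian of a stationary field with spectral measure $\mu$ is determined by the quartic form $P(y)=\int(u\cdot y)^4\dx\mu(u)$. Let $\mathcal D(P)$ be its expected absolute determinant. The function $\mathcal D$ is homogeneous of degree $d/2$, and $\mathcal D(P\circ L)=\det(L)^2\mathcal D(P)$. In particular, the derivative of $\log\mathcal D$ at $|y|^4$ in the direction $P'$ is $\frac d2\int P'\dx\sigma$.

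For $q(u)=u\cdot Su$ and $t'=\frac{2t}{d+4}$, the form $P$ is a fixed multiple of
\[
|y|^4+2t'|y|^2\,y\cdot Sy=\big(y\cdot(\mathrm{Id}+t'S)y\big)^2-t'^2(y\cdot Sy)^2 .
\]
So $\log\mathcal D$ changes by $-t'^2(\frac12+\frac1{d+2})\Tr S^2+O(t^3)$. The logarithm of the density of the gradient at $0$ changes by $\frac{t^2}{(d+2)^2}\Tr S^2+O(t^3)$. Therefore
\begin{equation}\label{eq:critvar}
\frac{\nu(tq)}{\nu_0}=1-\frac{d\,t^2\Tr S^2}{(d+2)^2(d+4)}+O(t^3),
\end{equation}
and $a\neq0$. If $d\geq3$, every value of $u\cdot v$ occurs on the equator, so $A_0\neq0$.

If $d=2$, then $\nu_0=\frac1{2\sqrt3\,\pi}$ and $a=a_2\cos2\theta+a_4\cos4\theta$. Equation~\eqref{eq:critvar} gives $a_2=-\frac43\nu_0$. For $q=\cos4\theta$, the law of the gradient is unchanged. Four times the determinant of the Hessian is distributed as $\xi^2-mU$, where $m=1+\frac t2\cos\varphi$. Here $\xi$ is standard Gaussian, $U$ is standard exponential, $\varphi$ is a uniform angle, and the three are independent. For fixed $m$,
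\[
\E|\xi^2-mU|=1-m+2m^{3/2}(m+2)^{-1/2}.
\]
Averaging over $\varphi$ gives $\nu(tq)/\nu_0=1+\frac{t^2}{48}+O(t^3)$, so that $a_4=\frac23\nu_0$. This is the announced kernel, and $a(u,u)\neq0$. Theorem~\ref{thm:examples} is proved.\qed

\section{Proofs of the explicit formulas and of the corollaries}\label{s:cor}

We now deduce the remaining statements of the introduction from Theorems~\ref{thm:main} and~\ref{thm:examples}.

\begin{proof}[Proof of Theorems~\ref{thm:vol} and~\ref{thm:crit}, and of Remark~\ref{rem:explicit}]
The existence of the limits, and their positivity for $p=2$ and for even $p\geq d$, are already proved. For $\cV_\ell$, the kernel~\eqref{eq:avol} is negative semi-definite. Hence $A_0$ and $\cA$ are non-positive, and they are non-zero by Section~\ref{ss:positive}. This gives the sign of $v_{p,d}$ for all $p\geq d$.

If $d=3$, the kernel $(u\cdot v)^2-\frac13$ has non-zero eigenvalues $\frac16,\frac14,\frac14$ on the circle. Therefore
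\[
v_{3,3}=-\frac{\pi^6}{2}\Big(\frac{4\sqrt3}{5\pi}\Big)^3\Big(\frac1{216}+\frac1{32}\Big)=-\frac{31\pi^3}{375\sqrt3}.
\]

Let $d=2$. The limit for $p=2$ is $a(u,u)^2$, which gives $v_{2,2}$ and $n_{2,2}$. Flow-invariant functions of $(x,u)$ are functions of the pole $x\times u\in\S^2$. Rotating $u$ by an angle $\theta$ and then applying $\Pi$ averages such a function over the circle of radius $\theta$ around the pole. On harmonics of degree $n$, this multiplies by the Legendre polynomial
\[
P_n(\cos\theta)=\sum_{m=0}^nc_mc_{n-m}e^{\ii(n-2m)\theta}.
\]
So $\cA$ acts on these $2n+1$ harmonics as the average of $a\,P_n(\cos\theta)$ over $\theta$. This average is zero for odd $n$. For $n=2j$, the kernels $\cos2\theta$ and $\cos4\theta$ give $c_{j-1}c_{j+1}$ and $c_{j-2}c_{j+2}$, where $c_m=0$ for $m<0$. The two series follow from the third part of Theorem~\ref{thm:main}. Finally, $c_{j-2}\leq2c_{j-1}$ and $c_{j+2}<c_{j+1}$, so all terms of the second series are positive.
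\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
The variance has order $L_2(R)$. For $p\geq3$, the standardized cumulant is $O(L_p(R)L_2(R)^{-p/2})$. This is $O((\log R)^{-p/2})$ if $d=2$, and it decays like a power of $R$ if $d\geq3$. Moments are polynomials in the cumulants, so they converge to the Gaussian ones. Convergence in distribution follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conc}]
For $j\geq2$ we have $\max(j,d)\leq jd/2$, so $\kappa_j(X_\ell)=O(R^{jd/2}\log R)$. The central moment of order $2n$ is a sum of products of such cumulants, indexed by the partitions without singletons. It is thus $O(R^{nd}\log^nR)$. Markov's inequality with $n$ large gives the probability bound.

Each element of a Haar-distributed basis has the law of $f/\|f\|_{L^2}$, and $\cV_\ell$ and $\cN_\ell$ do not depend on the norm of $f$. There are $O(\ell^{d-1})$ elements of degree $\ell$. A union bound, with $\epsilon/2$ in place of $\epsilon$ and $m=d+1$, and the Borel--Cantelli lemma complete the proof.
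\end{proof}

\end{document}
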